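# Maximal Current and Shock Motion for TASEP with Several Slow Bonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** One slow bond of rate $r<1$ lowers the maximal current of the totally asymmetric simple exclusion process (TASEP) to a value $J<\frac14$. Simulations going back to Chou and Lakatos indicate that further slow bonds of the same rate lower it again, by an amount that depends on their spacing. Later simulations suggest that a shock wanders between two such bonds. We determine both effects for every $r\in(0,1)$. For any finite or infinite set of at least two slow bonds, the additional loss of current is of order $1/d$, where $d$ is the smallest spacing. For two bonds it is asymptotic to $\sigma^2/(d\sqrt{1-4J})$, where $\sigma^2$ is the asymptotic variance of the current through one slow bond. On the time scale $d^2$ the shock converges to a reflected Brownian motion, and the limiting stationary density profile between the bonds is linear.

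## 1 Introduction

In TASEP on $\mathbb Z$, particles attempt rightward jumps at rate one, and attempts onto occupied sites are suppressed. Janowsky and Lebowitz [JL] asked whether lowering the rate of a single bond always lowers the maximal current. Basu, Sidoravicius and Sly [BSiS] proved that it does.

In applications there is rarely just one bottleneck. When TASEP models ribosomes on messenger RNA, for example, every rare codon is a slow bond. At the hydrodynamic level, well separated slow bonds of equal rate carry the same current as one. Numerical work shows that they nevertheless interact over long distances [CL, DSZ]. The stationary measures are not explicit even for one slow bond, and to our knowledge neither the size of this interaction nor the state between two bottlenecks had been determined rigorously. This paper determines both.

### 1.1 Formal Definitions and Main Results

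Fix $r\in(0,1)$. Bond $x$ joins the sites $x$ and $x+1$. For $S\subseteq\mathbb Z$, let $(\eta_t)$ be the TASEP in which jumps across bond $x$ are attempted at rate $r$ if $x\in S$, and at rate $1$ otherwise. We start from the step configuration $\mathbf 1_{(-\infty,0]}$. The *maximal current* $J_S$ is the limiting number of jumps across bond $0$ per unit time. Put
$$J=J(r)=J_{\{0\}},\qquad \beta=\sqrt{1-4J},\qquad \kappa=\frac\beta2,\qquad \rho=\frac12-\kappa .$$
Thus $J=\frac14-\kappa^2=\rho(1-\rho)$, and $\kappa>0$ by [BSiS]. Let $Z_0(t)$ be the number of jumps across bond $0$ up to time $t$ when $S=\{0\}$. We shall see in Section 2 that
$$\sigma^2=\lim_{t\to\infty}t^{-1}\operatorname{Var}Z_0(t)$$
exists and lies in $(0,\infty)$.

Our first result says that the closest pair of slow bonds decides the order of the loss, however many others there are.

**Theorem 1.** *There are $c,C>0$, depending only on $r$, such that the following holds. If $S\subseteq\mathbb Z$ has at least two points and $d$ is the smallest distance between two of them, then*
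$$\frac cd\le J-J_S\le \frac Cd .$$

For a dilated finite pattern we find the constant.

**Theorem 2.** *For each finite $A\subset\mathbb Z$ with at least two points there is $\lambda(A)\in(0,\infty)$, not depending on $r$, such that*
$$\lim_{d\to\infty}d\,(J-J_{dA})=\lambda(A)\,\frac{\sigma^2}{\beta}.$$
*Moreover $\lambda(\{0,1\})=1$, so that*
$$J_{\{0,d\}}=J-\frac{\sigma^2+o(1)}{d\sqrt{1-4J}} .$$

Now take $S=\{0,d\}$. For $x\in[0,1]\cap d^{-1}\mathbb Z$ let
$$\Phi^d_t(x)=\frac1d\sum_{i=1}^{xd}\eta_t(i),$$
and interpolate linearly. A shock at $z\in[0,1]$, with density $\rho$ on its left and $1-\rho$ on its right, has the integrated profile
$$\phi_z(x)=\rho x+\beta(x-z)^+ .$$

**Theorem 3.** *Let $S=\{0,d\}$ and $d\to\infty$.*

*(a) Let $X$ be Brownian motion with variance $2\sigma^2/\beta^2$ per unit time, started at $1$ and reflected in $[0,1]$. Then $\Phi^d_{sd^2}(x)$ converges in law to $\phi_{X(s)}(x)$, locally uniformly in $(s,x)\in(0,\infty)\times[0,1]$.*

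*(b) If $t_d/d^2\to\infty$, then $\Phi^d_{t_d}$ converges in law in $C[0,1]$ to $\phi_U$, where $U$ is uniform on $[0,1]$.*

Write $\nu_\alpha$ for the product Bernoulli measure of density $\alpha$.

**Corollary 1.1.** *Let $S=\{0,d\}$, $x\in(0,1)$ and $t_d/d^2\to\infty$. The law of $\eta_{t_d}$, seen from the site $\lfloor xd\rfloor$, converges weakly to*
$$(1-x)\,\nu_\rho+x\,\nu_{1-\rho}.$$
*The same holds if the law of $\eta_{t_d}$ is replaced by any weak limit point, as $t\to\infty$, of the time averaged laws of $(\eta_t)$.*

These limit points are invariant measures. Their density near $xd$ therefore tends to the linear function $\rho+\beta x$.

### 1.2 Background

Seppäläinen [Se2] obtained the hydrodynamic limit with one slow bond in terms of $J$. After [BSiS] proved that $J<\frac14$, Basu, Sarkar and Sly [BSaS] showed that the process converges to an invariant measure with asymptotic densities $1-\rho$ and $\rho$. They also proved localization of geodesics and a central limit theorem in the associated last passage model. Section 2 contains versions of these last two facts in the coordinates we need. The comparison of excursions used there comes from [BSiS, BSaS].

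Chou and Lakatos [CL] studied several slow bonds by simulation and mean field approximation. They found that clustered defects reduce the current more than dispersed ones. Dong, Schmittmann and Zia [DSZ] observed a nearly linear profile between two equal bottlenecks. They attributed it to a wandering shock, as in the domain wall picture of [KSKS].

When $r\to0$ with $d$ fixed, the sites between two slow bonds act as an $M/M/1$ queue of capacity $d$. The current is then $rd/(d+1)$ to first order. Theorem 2 is the corresponding statement at fixed $r$, including $r$ near one. Its constant has the form of the loss rate of a balanced Brownian queue with a finite buffer [Ha], with effective buffer size $\beta d$. For throughput bounds that are uniform in the number of servers of a tandem line, see Martin [Ma].

The constants $J$ and $\sigma$ remain non-explicit. Also, we do not prove that $J_{\{0,d\}}$ increases at every step $d\to d+1$, as the simulations suggest. Theorem 2 gives $J_{\{0,d'\}}>J_{\{0,d\}}$ whenever $d'\ge(1+\varepsilon)d$ and $d\ge d_0(r,\varepsilon)$.

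### 1.3 TASEP and First Passage Percolation

We use a path form of Seppäläinen's variational coupling [Se1]. Give each bond an independent Poisson process of rate one, and mark each point independently with probability $r$. In the system $S$, clock $x$ rings at the marked points of its process if $x\in S$, and at all of its points otherwise. This defines all systems on one probability space.

A *path for $S$* in $[0,\infty)\times\mathbb Z$ is a finite concatenation of steps of two kinds.

- A *jump* from $(t,x)$ to $(t,x\pm1)$ costs $\frac12$.
- A *wait* from $(u,x)$ to $(v,x)$, with $u<v$, costs nothing. It is allowed only if clock $x$ does not ring in $(u,v]$.

Let $G_S(s,y;t,x)$ be the least cost of a path from $(s,y)$ to $(t,x)$, and call a minimizer a *geodesic*. The set $[0,\infty)\times\{a\}$ is called *line $a$*. It is *slow* if $a\in S$.

Let $H(t,x)=G_S(0,0;t,x)$. Then $H(0,x)=|x|/2$. When clock $x$ rings, the value at $x$ becomes $\frac12$ plus the smaller of its two neighbouring values, and no other value changes. (Check this by induction over the rings for paths confined to a finite interval, and then enlarge the interval.) These are the dynamics of the TASEP height function, so we may take
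$$\eta_t(x)=\tfrac12+H(t,x-1)-H(t,x).\tag{1}$$
In particular $H(t,0)$ counts the jumps across bond $0$.

The following properties are immediate from the definition.

- **(F1)** For $s\le u\le t$, $\;G_S(s,y;t,x)=\min_z\{G_S(s,y;u,z)+G_S(u,z;t,x)\}$.
- **(F2)** $G_S(s,y;t,x)\ge|x-y|/2$, and $G_S$ is $\frac12$-Lipschitz in each of $x$ and $y$.
- **(F3)** $G_S(s,y;t,x)$ does not decrease when $[s,t]$ is enlarged. Also, $G_S(s,x;t,x)$ is at most the number of Poisson points of bond $x$ in $(s,t]$, because each ring can be avoided at cost one.
- **(F4)** $G_S$ is nonincreasing in $S$. A path for $S$ is a path for $S'\subseteq S$ if $S'$ contains every slow line on which it waits.
- **(F5)** Passage times over disjoint time intervals are independent, and their law is invariant under time shifts.

By the subadditive ergodic theorem,
$$J_S=\lim_{t\to\infty}\frac{H(t,0)}t=\inf_{t>0}\frac{\mathbb E\,G_S(0,0;t,0)}t,\tag{2}$$
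with convergence almost surely and in $L^1$. By (F2), translating $S$ does not change $J_S$.

### 1.4 The Inputs from Earlier Work

**Theorem 1.2** (Rost [Ro]). *For each $v\in\mathbb R$, $\;t^{-1}G_\emptyset(0,0;t,\lfloor vt\rfloor)\to g(v)$ in $L^1$. Here $g(v)=(1+v^2)/4$ for $|v|\le1$, and $g(v)=|v|/2$ otherwise.*

For $\theta\in[0,\frac12]$ we have $g(v)\ge\frac14-\theta^2+\theta|v|$, with equality at $|v|=2\theta$. Subadditivity therefore gives
$$\mathbb E\,G_\emptyset(0,0;t,x)\ge(\tfrac14-\theta^2)t+\theta|x|\qquad\text{for all }t,x.\tag{3}$$

**Theorem 1.3** ([BSiS]). *For every $r\in(0,1)$, $\;J(r)<\frac14$.*

The next statement is the constant profile case of the local equilibrium theorem of Bahadoran and Mountford. It is needed only for Corollary 1.1.

**Theorem 1.4** ([BM]). *Let $\eta^n$ be deterministic configurations such that $n^{-1}\sum_{an\le i\le bn}\eta^n(i)\to\alpha(b-a)$ for all $a<b$. For every $t>0$, the law at time $nt$ of homogeneous TASEP started from $\eta^n$ converges weakly to $\nu_\alpha$.*

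### 1.5 Outline of the Proofs

A path that follows a slow line pays $J$ per unit time, with Brownian fluctuations of variance $\sigma^2$. It stays close to that line, so the fluctuations along distant lines are asymptotically independent.

A path can exploit these fluctuations by changing lines. The cheapest crossing of a distance $d$ is made at speed $2\kappa$, and it costs $\kappa d$ more than staying on a slow line. A change of line is thus profitable about once in time $d^2$, and the gain is of order $d$. This is the origin of the order $1/d$.

We make this precise by bounding $G_S$ on both sides by a *switching model*. For two lines, the Brownian switching model is solved by two-sided reflection, which gives both the constant and the motion of the shock. For infinitely many lines we combine the lower comparison with a sum over coarse grained paths.

### 1.6 Notations

We write
$$G_a(u,v)=G_{\{a\}}(u,a;v,a),\qquad Z_a(t)=G_a(0,t),\qquad W_a(s)=\frac{Z_a(sd^2)-Jsd^2}{d}.$$
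Constants $c,C>0$ depend only on $r$ unless a subscript says otherwise, and may change between lines. Events indexed by $d$ hold *with overwhelming probability* if they fail with probability $O(d^{-k})$ for every $k$.

### 1.7 Organization of the Paper

Section 2 develops the estimates for a single slow bond, and Section 3 proves the comparison with the switching model. Theorems 1 and 2 are proved in Section 4. Theorem 3 and Corollary 1.1 are proved in Section 5. Two technical lemmas are proved in Appendix A.

## 2 Geodesics Near a Slow Bond

We begin with a concentration bound that is uniform in $S$. Its proof, by Kesten's martingale method [Ke], is in Appendix A.

**Lemma 2.1.** *Let $G=G_S(s,y;t,x)$. For $|\theta|\le1$,*
$$\mathbb E\,e^{\theta(G-\mathbb EG)}\le e^{C\theta^2(t-s+1)}.$$
*Consequently $\mathbb P(|G-\mathbb EG|\ge z)\le2\exp\big(-c\min\{z^2/(t-s+1),\,z\}\big)$.*

Call a time interval $[u_1,u_2]$ *free for $a$* if $G_a(u_1,u_2)=G_\emptyset(u_1,a;u_2,a)$. Let $R_a(u)$ be the supremum of $G_a(u_1,u_2)$ over all free intervals that meet $[\lfloor u\rfloor,\lfloor u\rfloor+1]$. Long free intervals are unlikely because $J<\frac14$, and this confines the geodesics.

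**Proposition 2.2.** *(i) $\mathbb P(R_a(u)\ge z)\le Ce^{-cz}$ for all $a,u,z$.*

*(ii) Let $S$ be finite, with $a=\min S$ and $b=\max S$. Suppose the endpoints of a geodesic for $S$ have positions in $[a,b]$. Then each of its points $(u,z)$ satisfies*
$$a-R_a(u)\le z\le b+R_b(u).$$

*Proof.* (i) Let $[u_1,u_2]$ be free. Put $p=\lfloor u_1\rfloor$, $q=\lceil u_2\rceil$ and $n=q-p$. If $n\ge2$, then (F3) gives
$$G_\emptyset(p+1,a;q-1,a)\le G_a(p,q).$$
The left side has mean at least $(n-2)/4$ by (3), and the right side has mean $Jn+o(n)$. By Theorem 1.3 and Lemma 2.1, for given $p,q$ this inequality has probability at most $Ce^{-cn}$.

At most $n+2$ integer intervals of length $n$ meet $[\lfloor u\rfloor,\lfloor u\rfloor+1]$. So with probability at least $1-Ce^{-cz}$, all the free intervals in the definition of $R_a(u)$ lie in one deterministic interval of length $z/4+1$. By (F3), $R_a(u)$ is then at most the number of Poisson points of bond $a$ in that interval. This proves (i).

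(ii) Suppose $z<a$. Consider the part of the geodesic from its last visit to line $a$ before $(u,z)$ to its next visit. Let $u_1,u_2$ be the times of these visits, and let $w$ be the cost of this part. It is itself a geodesic, and it waits on no slow line. By (F4),
$$w=G_S(u_1,a;u_2,a)\le G_a(u_1,u_2)\le G_\emptyset(u_1,a;u_2,a)\le w.$$
Hence $[u_1,u_2]$ is free, and $a-z\le w\le R_a(u)$. The case $z>b$ is the same. ∎

**Corollary 2.3.** *For $u\le v$,*
$$0\le G_a(u,v)-\big(Z_a(v)-Z_a(u)\big)\le R_a(u).\tag{4}$$
*If $S$ is finite, with $\min S=0$ and $\max S=b$, then for all $t$,*
$$0\le\mathbb E\,G_S(0,0;t,0)-J_St\le b+C.\tag{5}$$

*Proof.* Suppose a geodesic from $(0,0)$ to $(v,0)$ passes through $(u,z)$. Then (F1) and (F2) give
$$0\le G_S(0,0;u,0)+G_S(u,0;v,0)-G_S(0,0;v,0)\le|z|.$$
For $S=\{0\}$, Proposition 2.2 yields (4). In general it gives $\mathbb E|z|\le b+C$. So $\mathbb E\,G_S(0,0;t,0)-b-C$ is superadditive in $t$, and (5) follows from (2). ∎

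### 2.1 Fluctuations Along a Slow Line

The next lemma shows that two slow lines never fluctuate in unison, even when they are adjacent. The proof is a change of measure of Cramér–Rao type.

**Lemma 2.4.** *There is $t_0=t_0(r)$ such that for all $t\ge t_0$ and $d\ge1$,*
$$\operatorname{Var}Z_0(t)\ge ct\qquad\text{and}\qquad\mathbb E|Z_0(t)-Z_d(t)|\ge c\sqrt t .$$

*Proof.* The number $1/J(r)$ is the time constant of exponential last passage percolation with the diagonal weights multiplied by $1/r$; see [Se2, BSiS]. A last passage time is a maximum of linear functions of the weights, so $1/J(r)$ is convex in $1/r$. It equals $4$ at $r=1$ and exceeds $4$ for $r<1$. Therefore
$$J(r')\ge J(r)+c(r'-r)\qquad\text{for }r'\in[r,1].$$

Let $\mathbb P'$ be the law under which points of bond $0$ in $(0,t]$ are marked with probability $r'=r+t^{-1/2}$. The marked and unmarked points form independent Poisson processes. Hence $\Lambda=d\mathbb P'/d\mathbb P$ satisfies
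$$\mathbb E\Lambda^2=\exp\Big(\frac1r+\frac1{1-r}\Big).$$
The variable $Z_d(t)$ does not depend on these marks. By (2) and (5),
$$\mathbb E'Z_0(t)\ge Jt+c\sqrt t,\qquad \mathbb E'Z_d(t)=\mathbb EZ_0(t)\le Jt+C.$$

Let $Y$ be either $Z_0(t)-\mathbb EZ_0(t)$ or $Z_0(t)-Z_d(t)$. Then $\mathbb E[\Lambda Y]\ge c\sqrt t$ for large $t$, so $\|Y\|_2\ge c\sqrt t$ by the Cauchy–Schwarz inequality. Lemma 2.1 gives $\|Y\|_4\le C\sqrt t$. The inequality $\|Y\|_2\le\|Y\|_1^{1/3}\|Y\|_4^{2/3}$ finishes the proof. ∎

We collect the uniform estimates in one event.

**Lemma 2.5.** *Fix $\delta>0$ and $L\ge1$. There is an event $\Omega_d$ of overwhelming probability with the following property. Let $0\le u\le v\le d^3$ and $|a|,|x|,|y|\le d^3$, and put $\tau=v-u$ and $\Delta=|x-y|$. Then on $\Omega_d$,*
$$R_a(u)\le d^{1/10},\tag{6}$$
$$|Z_a(v)-Z_a(u)-J\tau|\le d^{1/10}\sqrt{\tau+1},\tag{7}$$
$$G_\emptyset(u,y;v,x)\ge(\tfrac14-\theta^2)\tau+\theta\Delta-d^{1/10}\sqrt{\tau+1}\quad\text{for }\theta\in[0,\tfrac12],\tag{8}$$
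$$G_\emptyset(u,y;v,x)\le J\tau+\kappa\Delta+\delta d\quad\text{if }\Delta=2\kappa\tau\le Ld.\tag{9}$$

*Proof.* By Lemma 2.1, Proposition 2.2 and a union bound, the following hold with overwhelming probability for all integer times and all positions in the given ranges.

- Each of $G_\emptyset(u,y;v,x)$ and $G_a(u,v)$ is within $d^{1/20}\sqrt{\tau+1}$ of its mean.
- $R_a(u)\le d^{1/20}$.
- No bond has more than $d^{1/20}$ Poisson points in $(u,u+1]$.

By (F1) and (F3), the first bound extends to real times at the price of a constant factor. Now (6) is clear, (7) follows from (4) and (5), and (8) follows from (3). Finally $g(2\kappa)=J+2\kappa^2$, so Theorem 1.2 shows that the mean of the left side of (9) is $J\tau+\kappa\Delta+o(d)$. ∎

**Proposition 2.6.** *The limit $\sigma^2$ exists and lies in $(0,\infty)$. Moreover:*

*(i) For finite $A\subset\mathbb Z$, the processes $(W_{da})_{a\in A}$ converge in law, locally uniformly, to $(\sigma B_a)_{a\in A}$. Here the $B_a$ are independent standard Brownian motions.*

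*(ii) There are random variables $\xi_a$, with all moments bounded uniformly in $a$ and $d$, such that on $\Omega_d$, for large $d$,*
$$|W_a(s)-W_a(s')|\le\xi_a|s-s'|^{1/4}+d^{-1/2}\qquad(s,s'\in[0,1],\ |a|\le d^3).$$

*Proof.* Let $\psi(t)$ be the standard deviation of $Z_0(t)$. By (4) and (F5),
$$\Big|\psi(u+v)-\sqrt{\psi(u)^2+\psi(v)^2}\Big|\le C.$$
Taking $u=v=2^kt$ shows that $V(t)=\lim_k2^{-k}\psi(2^kt)^2$ exists and that $|\sqrt{V(t)}-\psi(t)|\le C$. The same inequality shows that $V$ is additive. Since $V$ is nonnegative, it is linear, say $V(t)=\sigma^2t$. Lemma 2.4 gives $\sigma>0$.

By (4), $Z_0(t)$ differs by $O(k)$ in $L^1$ from a sum of $k=\lfloor t^{1/4}\rfloor$ independent copies of $Z_0(t/k)$. By Lemma 2.1, these have fourth central moments $O((t/k)^2)$. Lyapunov's theorem and (5) then show that $t^{-1/2}(Z_0(t)-Jt)$ tends in law to $N(0,\sigma^2)$. By (4) and (F5), increments over disjoint intervals are asymptotically independent.

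Lemma 2.1, (4) and (5) also give
$$\|Z_a(v)-Z_a(u)-J(v-u)\|_p\le C_p\sqrt{v-u}\qquad(v-u\ge1).$$
Let $\overline W_a$ be the linear interpolation of $W_a$ along $d^{-2}\mathbb Z$. By Kolmogorov's criterion, its $\frac14$-Hölder seminorm on any fixed compact interval has bounded moments. On $\Omega_d$, (7) gives $|W_a-\overline W_a|\le Cd^{-9/10}$. This proves (ii), and the convergence in (i) for a single $a$.

On $\Omega_d$, Proposition 2.2 and (6) show that for $t\le d^3$ the geodesics defining $Z_{da}(t)$ stay in the strip $|x-da|<d/2$. Passage times restricted to these disjoint strips are independent. This gives the joint convergence. ∎

## 3 Comparison with a Switching Model

Let $S\subseteq\mathbb Z$, let $f=(f_a)_{a\in S}$ be real functions of time, and let $\theta>0$. A *schedule* from $(s,y)$ to $(t,x)$ consists of lines $b_0,\dots,b_k\in S$ with $b_l\ne b_{l-1}$, and times $s=t_0\le t_1\le\dots\le t_{k+1}=t$. It has $k$ *switches*, and its *length* is
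$$|y-b_0|+\sum_{l=1}^k|b_l-b_{l-1}|+|b_k-x|.$$
Its *$\theta$-cost* is
$$\sum_{l=0}^k\big(f_{b_l}(t_{l+1})-f_{b_l}(t_l)\big)+\theta\cdot\text{length}.$$
Let $M^f_\theta(s,y;t,x)$ be the infimum of the $\theta$-costs of all schedules. The main result of this section is the following.

**Proposition 3.1.** *Let $A\subset\mathbb Z$ be finite, with $\min A=0$ and $\max A=L\ge1$. Regard $W=(W_{da})_{a\in A}$ as a family indexed by $A$. For each $K>0$,*
$$\sup\left|\frac{G_{dA}(sd^2,yd;td^2,xd)-J(t-s)d^2}{d}-M^W_\kappa(s,y;t,x)\right|\longrightarrow0$$
*in probability. The supremum is over $s\ge0$, $\;s+d^{-2/3}\le t\le K$, and $x,y\in[0,L]\cap d^{-1}\mathbb Z$.*

The proof converts paths into schedules and schedules into paths. Each switch creates an error that is small compared with $d$. We absorb these errors by changing $\theta$ slightly, so no bound on the number of switches is needed at this stage.

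In the next two lemmas, $\delta\in(0,\kappa)$ is fixed, $d$ is large, $\Omega_d$ holds, and costs of schedules refer to $f_a=Z_a$.

**Lemma 3.2.** *Suppose distinct points of $S$ are at distance at least $d$. Let $\pi$ be a path for $S$ from $(s,y)$ to $(t,x)$ that lies in $[0,d^3]\times[-d^3,d^3]$.*

*(a) If $\pi$ meets no slow line, its cost is at least*
$$\max\{J(t-s),\,Z_0(t)-Z_0(s)\}+c_\delta(t-s)+(\kappa-\delta)|x-y|-\delta d.$$

*(b) Otherwise there is a schedule, using only lines visited by $\pi$, whose $(\kappa-\delta)$-cost is at most the cost of $\pi$ plus $\delta d$.*

*Proof.* Put $\theta=\kappa-\delta/2$ and $c_\delta=(\kappa^2-\theta^2)/2$, so that $\frac14-\theta^2=J+2c_\delta$. Note that
$$2d^{1/10}\sqrt{\tau+1}\le c_\delta\tau+C_\delta d^{1/5}.$$
In the notation of Lemma 2.5, (7) and (8) therefore give, for every $|a|\le d^3$,
$$G_\emptyset(u,y;v,x)\ge\max\{J\tau,\,Z_a(v)-Z_a(u)\}+c_\delta\tau+(\kappa-\tfrac\delta2)\Delta-C_\delta d^{1/5}.\tag{10}$$
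Part (a) follows from (F4).

For (b), list the slow lines visited by $\pi$ in order and delete consecutive repetitions. This gives $b_0,\dots,b_k$. Call the part of $\pi$ from the first to the last visit of the $l$th run its $l$th *sojourn*. The rest of $\pi$ consists of an initial piece, $k$ crossings and a final piece. For $1\le l\le k$, let $t_l$ be the time at which the $l$th sojourn begins.

The $l$th sojourn is a path for $\{b_l\}$. By (4), its cost is at least the increment of $Z_{b_l}$ over its time interval.

All other pieces are paths for $\emptyset$, so (10) applies to them. Use $a=b_0$ for the initial piece, and $a=b_l$ for the piece that follows the $l$th sojourn. A crossing has $\Delta\ge d$, and hence
$$(\kappa-\tfrac\delta2)\Delta-C_\delta d^{1/5}\ge(\kappa-\delta)\Delta.$$
The two end pieces lose at most $2C_\delta d^{1/5}\le\delta d$ together. Adding these bounds proves (b). ∎

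**Lemma 3.3.** *Let $S=dA$, with $A$ as in Proposition 3.1. Let $x,y\in[0,Ld]$, $\;s\ge0$, and $s+d^{4/3}\le t\le d^3$. Then*
$$G_S(s,y;t,x)\le M^Z_{\kappa+2\delta}(s,y;t,x)+4\delta d.$$

*Proof.* Take a schedule with $k$ switches. Partition $[s,t]$ into intervals with lengths in $[d^{4/3},2d^{4/3}]$, each closed on the left, with the last one closed at both ends. Move every switching time to the left endpoint of its interval. By (7), each such move changes the cost by $O(d^{1/10+2/3})=o(d)$.

Next merge simultaneous switches, and merge those at time $s$ into the initial displacement. By the triangle inequality this does not increase the cost. The new schedule has at most $k$ switches and stays on each of its lines for time at least $d^{4/3}$.

We realize it as a path. Perform the initial displacement and each switch at the beginning of the corresponding stay, and the final displacement at the end of the last stay. For a displacement $\Delta$, use a geodesic for $\emptyset$ of duration $\Delta/(2\kappa)=O(d)$. By (9) and (7), its cost is at most
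$$\kappa\Delta+\delta d+o(d)$$
plus the increment of $Z_b$ over that time, where $b$ is the line of the stay.

During the rest of the stay use a geodesic for $\{b\}$. By (4) and (6), its cost exceeds the increment of $Z_b$ by at most $d^{1/10}$.

By (F4), all these pieces are paths for $S$. Their total cost is at most the $\kappa$-cost of the original schedule plus $2\delta d(k+2)$. That schedule has length at least $kd$, which gives the claim. ∎

We also need the following continuity property, proved in Appendix A.

**Lemma 3.4.** *Let $A\subset[0,L]\cap\mathbb Z$ be nonempty. Suppose $f^n_a\to f_a$ uniformly on $[0,K]$ for each $a\in A$, the $f_a$ are continuous, and $\theta_n\to\theta>0$. Then $M^{f^n}_{\theta_n}\to M^f_\theta$ uniformly over $0\le s\le t\le K$ and $x,y\in[0,L]$.*

*Proof of Proposition 3.1.* Work on $\Omega_d$. By Proposition 2.2 and (6), the geodesics in question lie in the region required by Lemma 3.2. In case (a) of that lemma, the term $c_\delta(t-s)d^2\ge c_\delta d^{4/3}$ is much larger than $Ld$. So in that case the path costs more than the schedule that stays on line $0$.

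Thus in both cases, Lemmas 3.2 and 3.3 show that the rescaled passage time lies between
$$M^W_{\kappa-\delta}-\delta\qquad\text{and}\qquad M^W_{\kappa+2\delta}+4\delta.$$
So does $M^W_\kappa$. By Proposition 2.6 and Lemma 3.4,
$$\sup\big(M^W_{\kappa+2\delta}-M^W_{\kappa-\delta}\big)$$
converges in law to the same supremum with $\sigma B$ in place of $W$. By Lemma 3.4 again, that limit tends to zero almost surely as $\delta\to0$. ∎

### 3.1 Two Lines and Reflection

For two lines the switching model can be solved. We recall the two-sided Skorokhod problem [Ha, Chapter 2]. Let $f_0,f_1$ be continuous and vanish at $0$, and let $|c_0-c_1|\le\kappa$. There are unique continuous nondecreasing functions $U_0,U_1$, vanishing at $0$, such that
$$Q=c_0-c_1+f_0-f_1-U_0+U_1$$
stays in $[-\kappa,\kappa]$, $\;U_0$ increases only when $Q=\kappa$, and $U_1$ increases only when $Q=-\kappa$.

**Lemma 3.5.** *Let $A=\{0,1\}$ and $F(t,x)=\min_{i\in A}\{c_i+M^f_\kappa(0,i;t,x)\}$. Then*
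$$F(t,j)=c_j+f_j(t)-U_j(t)\qquad(j=0,1).$$
*Moreover, with $X=\frac12-Q/\beta$,*
$$\frac x2+F(t,0)-F(t,x)=\phi_{X(t)}(x)\qquad(x\in[0,1]).$$

*Proof.* Put $F_j=c_j+f_j-U_j$. The increments of $F_j$ are at most those of $f_j$, and $|F_0-F_1|=|Q|\le\kappa$. Following any schedule, we get $F_j(t)\le F(t,j)$.

For the reverse inequality, build a schedule backwards from $(t,j)$. Stay on line $j$ back to the last time at which $F_j=F_{1-j}+\kappa$, switch there, and repeat. If there is no such time, stay on the current line back to time $0$ and stop. The function $U_j$ is constant during each stay on line $j$, so all the inequalities above are equalities along this schedule. Between consecutive switches the continuous function $Q$ crosses $[-\kappa,\kappa]$, so there are finitely many switches.

Finally $F(t,x)=\min_j\{F_j(t)+\kappa|x-j|\}$. Hence
$$F(t,x)-F(t,0)=\min\{\kappa x,\ \kappa(1-x)-Q(t)\}=\kappa x-\beta(x-X(t))^+,$$
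which is the second claim. ∎

For $c_0=0$ and $c_1=\kappa$, the triangle inequality gives $F(t,x)=M^f_\kappa(0,0;t,x)$, and $X(0)=1$.

## 4 The Maximal Current

For the upper bound in Theorem 1 we must control a path that has infinitely many slow lines at its disposal. We first do this in expectation, over one time interval of length $d^2$.

**Lemma 4.1.** *Let $d$ be large, and suppose distinct points of $S$ are at distance at least $d$. Then for all $x,y$,*
$$\mathbb E\,G_S(0,y;d^2,x)\ge Jd^2+\frac\kappa4|x-y|-Cd.$$

*Proof.* Translating $S$, we may take $y=0$. If $|x|\ge d^2$, the claim follows from (F2). So let $|x|<d^2$, and write $G=G_S(0,0;d^2,x)$.

Take $\delta=\kappa/2$. Work on the event that $\Omega_d$ holds and bond $0$ has at most $2d^2$ Poisson points in $(0,d^2]$. This event has overwhelming probability. Since $G\ge0$, discarding its complement costs only $o(1)$. On this event a geodesic makes at most $5d^2$ jumps, so Lemma 3.2 applies. In case (a) we have $G\ge Jd^2+\frac\kappa4|x|-Cd$ directly.

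In case (b), let $\ell$ be the length of the resulting schedule and put $n=\lfloor\ell/d\rfloor+1$. Then $\ell\ge|x|$, the schedule has at most $n$ stays, and all its lines lie in $[-nd,nd]$. Let $\xi_n^*$ be the maximum of $\xi_a$ over the at most $2n+1$ points $a\in S\cap[-nd,nd]$, with $\xi_n^*=0$ if there are none.

The rescaled durations of the stays add up to one, so their fourth roots add up to at most $n^{3/4}$. By Proposition 2.6(ii),
$$G-Jd^2\ge\frac\kappa4|x|+d\Big(\frac\kappa4(n-1)-\xi_n^*n^{3/4}-nd^{-1/2}-\delta\Big)\ge\frac\kappa4|x|-d(Y+C),$$
where
$$Y=\sup_{n\ge1}\big(\xi_n^*n^{3/4}-\kappa n/8\big)^+.$$
The sixteenth moments of the $\xi_a$ are bounded, so
$$\mathbb EY\le\sum_{n\ge1}n^{3/4}\,\mathbb E\big[\xi_n^*;\ \xi_n^*>\kappa n^{1/4}/8\big]\le C\sum_{n\ge1}n^{3/4}\cdot n\cdot n^{-15/4}\le C.\qquad∎$$

*Proof of Theorem 1.* We start with the lower bound. By (F4) and translation, it suffices to treat $S=\{0,d\}$. By (F2) and (F4),
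$$G_S(0,0;t,0)\le\min\{Z_0(t),Z_d(t)\}+d.$$
Take expectations and use (2), (5) and Lemma 2.4. For $t\ge t_0$,
$$J_St\le Jt+C+d-c\sqrt t.$$
With $t=Kd^2$ and $K=K(r)$ large, this gives $J-J_S\ge1/(Kd)$.

For the upper bound we may assume $d$ is large. We sum over coarse grained paths, in the manner of Alexander [Al]. Define
$$Y_k(i,j)=\frac{G_S\big((k-1)d^2,id;\,kd^2,jd\big)-Jd^2}{d}.$$
Lemma 4.1, together with Lemma 2.1 for $\theta=-1/d$, gives
$$\mathbb E\,e^{-Y_k(i,j)}\le Ce^{-\kappa|i-j|/4}.$$
Round the position of a geodesic at each time $kd^2$ to the nearest multiple of $d$. By (F2),
$$\frac{G_S(0,0;nd^2,0)-Jnd^2}{d}\ge\inf\sum_{k=1}^nY_k(i_{k-1},i_k)-n,$$
where the infimum is over integer sequences with $i_0=i_n=0$.

The arrays $Y_k$ are independent for different $k$. Summing over all sequences gives
$$\mathbb E\exp\Big(-\frac{G_S(0,0;nd^2,0)-Jnd^2}{d}\Big)\le\Big(C\sum_{j\in\mathbb Z}e^{-\kappa|j|/4}\Big)^n.$$
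By Jensen's inequality, $\mathbb E\,G_S(0,0;nd^2,0)\ge Jnd^2-Cnd$. Dividing by $nd^2$ and letting $n\to\infty$ yields $J_S\ge J-C/d$. ∎

*Proof of Theorem 2.* Translate $A$ so that $\min A=0$, and let $L=\max A$. Fix $K>0$. By Propositions 2.6 and 3.1 and Lemma 3.4,
$$\frac{G_{dA}(0,0;Kd^2,0)-JKd^2}{d}\ \Longrightarrow\ M^{\sigma B}_\kappa(0,0;K,0).$$
By Lemma 2.1, the variances on the left are bounded. Convergence in law then forces the means to be bounded, so the variables are uniformly integrable. Their means therefore converge to the finite number
$$\mu(K)=\mathbb E\,M^{\sigma B}_\kappa(0,0;K,0).$$
Combining this with (5) for $S=dA$, we obtain
$$\frac{\mu(K)-L}{K}\le\liminf_{d\to\infty}d(J_{dA}-J)\le\limsup_{d\to\infty}d(J_{dA}-J)\le\frac{\mu(K)}K .$$
Since $K$ is arbitrary, $\lim_d d(J_{dA}-J)$ and $\lim_K\mu(K)/K$ both exist and are equal.

By Brownian scaling,
$$\mu(K)=\beta\,\mathbb E\,M^B_{1/2}(0,0;K\sigma^2/\beta^2,0).$$
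So $d(J-J_{dA})\to\lambda(A)\sigma^2/\beta$, where
$$\lambda(A)=-\lim_{K\to\infty}\frac1K\,\mathbb E\,M^B_{1/2}(0,0;K,0).$$
This number does not involve $r$. It is positive and finite by Theorem 1.

Now let $A=\{0,1\}$. Apply Lemma 3.5 with $f=\sigma B$, $\;c_0=0$ and $c_1=\kappa$. It gives $\mu(K)=-\mathbb EU_0(K)$. Since $Q$ is bounded,
$$\mathbb EU_0(K)-\mathbb EU_1(K)=O(1).$$
Itô's formula for $Q^2$ gives
$$\mathbb EQ(K)^2-Q(0)^2=2\sigma^2K-2\kappa\,\mathbb E\big[U_0(K)+U_1(K)\big].$$
Hence $\mathbb EU_0(K)=\sigma^2K/(2\kappa)+O(1)$. As $2\kappa=\beta$, we get $\lambda(\{0,1\})=1$. ∎

## 5 The Shock Between Two Slow Bonds

Here $S=\{0,d\}$. By (1),
$$\Phi^d_t(x)=\frac x2+\frac{H(t,0)-H(t,xd)}{d}.\tag{11}$$
Part (a) of Theorem 3 follows directly from Section 3. In part (b) the time $t_d$ may be far beyond the range of the comparison. We therefore restart the process at time $t_d-Kd^2$, and use the fact that Proposition 2.2 is uniform in time.

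*Proof of Theorem 3.* (a) By Propositions 2.6 and 3.1 and Lemma 3.4, $(H(sd^2,xd)-Jsd^2)/d$ converges in law to $M^{\sigma B}_\kappa(0,0;s,x)$, locally uniformly for $s>0$. Apply (11) and Lemma 3.5. The process $Q$ is the reflection of $\sigma(B_0-B_1)$ in $[-\kappa,\kappa]$, started at $-\kappa$. Hence $X=\frac12-Q/\beta$ is the reflected Brownian motion in the statement.

(b) The functions $\Phi^d_{t_d}$ are $1$-Lipschitz and vanish at $0$, so their laws are tight. Let $\Phi$ be a subsequential limit in law. Fix $K>0$ and put $s_d=t_d-Kd^2$.

Proposition 2.2 controls the position at time $s_d$ of every geodesic from $(0,0)$ to a point $(t_d,x)$ with $0\le x\le d$. By (F1) and (F2), for all such $x$,
$$0\le\min_{0\le y\le d}\big\{H(s_d,y)+G_S(s_d,y;t_d,x)\big\}-H(t_d,x)\le R_0(s_d)+R_d(s_d).$$
The right side has bounded mean.

Construct $W$ from the Poisson points after time $s_d$. For $i=0,1$ define
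$$c_i=\min_{y\in[0,1]\cap d^{-1}\mathbb Z}\Big\{\frac{H(s_d,yd)-H(s_d,0)}d+\kappa|y-i|\Big\}.$$
The pair $(c_0,c_1)$ is bounded, is independent of $W$, and satisfies $|c_0-c_1|\le\kappa$. Also,
$$M^W_\kappa(0,y;K,x)=\min_i\big\{\kappa|y-i|+M^W_\kappa(0,i;K,x)\big\}.$$
So Proposition 3.1, shifted in time, gives
$$\frac{H(t_d,xd)-H(s_d,0)-JKd^2}{d}=\min_i\big\{c_i+M^W_\kappa(0,i;K,x)\big\}+o(1)$$
in probability, uniformly in $x$.

Pass to a further subsequence along which $(c_0,c_1)$ converges in law. By (11) and Lemmas 3.4 and 3.5, $\Phi$ has the law of $\phi_{X(K)}$. Here $X$ is the reflected Brownian motion of part (a), started from some distribution on $[0,1]$ that may depend on $K$.

As $K\to\infty$, the law of $X(K)$ tends to the uniform law, uniformly over initial distributions. The law of $\Phi$ does not depend on $K$, so it is the law of $\phi_U$. ∎

*Proof of Corollary 1.1.* Choose $\varepsilon>0$ such that $I=[x-4\varepsilon,x+4\varepsilon]\subset(0,1)$. Apply Theorem 3(b) at the times $t_d-\varepsilon d$. By Skorokhod's representation theorem, we may assume that the profiles converge to $\phi_U$ almost surely.

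Condition on the configurations at these times, and suppose $U>x+4\varepsilon$. On $dI$ they then have asymptotically constant density $\rho$. Modify them outside $dI$ so that this holds on the whole line. Run homogeneous TASEP from the modified configurations for time $\varepsilon d$, using the same clocks as the original process inside $dI$.

Disagreements between the two processes spread inwards from the ends of $dI$ no faster than Poisson processes of rate one. With probability tending to one, they do not come within distance $\varepsilon d$ of $xd$. By Theorem 1.4, the conditional law seen from $\lfloor xd\rfloor$ tends to $\nu_\rho$.

If $U<x-4\varepsilon$, the same argument gives $\nu_{1-\rho}$. Letting $\varepsilon\to0$ proves the first claim.

The first claim holds for every choice of $t_d$ with $t_d/d^2\to\infty$. Hence the expectation of any local function converges uniformly over $t\ge d^3$. The second claim follows. ∎

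## Appendix A: Proofs of Two Technical Lemmas

*Proof of Lemma 2.1.* Split $(s,t]$ into $\lceil t-s\rceil$ intervals $(u_{k-1},u_k]$ of length at most one. Let $\mathcal F_k$ be generated by the marked Poisson processes up to time $u_k$. Define
$$G^{(k)}=\min_z\big\{G_S(s,y;u_{k-1},z)+G_S(u_k,z;t,x)\big\},$$
and let $z_k$ be the smallest minimizer. Neither depends on the points in $(u_{k-1},u_k]$.

Let $N_k$ be the number of points of bond $z_k$ in that interval. By (F1)–(F3),
$$0\le G-G^{(k)}\le N_k.$$
Given all points outside the interval, $N_k$ is Poisson with mean at most one.

The martingale difference $D_k=\mathbb E[G\mid\mathcal F_k]-\mathbb E[G\mid\mathcal F_{k-1}]$ is unchanged if $G$ is replaced by $G-G^{(k)}$. So $|D_k|\le1+\mathbb E[N_k\mid\mathcal F_k]$, and Jensen's inequality gives $\mathbb E[e^{|D_k|}\mid\mathcal F_{k-1}]\le C$.

For $|\theta|\le1$ we have $e^{\theta D}\le1+\theta D+\theta^2e^{|D|}$. Therefore
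$$\mathbb E[e^{\theta D_k}\mid\mathcal F_{k-1}]\le e^{C\theta^2}.$$
Multiplying over $k$ gives the first claim. The second follows from Markov's inequality. ∎

*Proof of Lemma 3.4.* Choose $\gamma>0$ and $m<\infty$ such that, for all large $n$, every $f^n_a$ and every $f_a$ is bounded by $m$ and oscillates by at most $\theta/4$ on intervals of length $\gamma$. We may also assume $\theta/2\le\theta_n\le2\theta$.

A schedule has at most $K/\gamma$ stays longer than $\gamma$. If it has $k$ switches, its cost for either $(f^n,\theta_n)$ or $(f,\theta)$ is therefore at least
$$\frac{k\theta}2-\frac{(k+1)\theta}4-\frac{2mK}\gamma .$$
A schedule without switches costs at most $2m+4\theta L$. So both infima may be restricted to schedules with at most $k_0$ switches, where $k_0$ does not depend on $n$ or on the endpoints.

For each such schedule, the two costs differ by at most
$$2(k_0+1)\max_a\|f^n_a-f_a\|_\infty+(k_0+2)L\,|\theta_n-\theta|,$$
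which tends to zero. ∎
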